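# Characteristic matrices and algebraic solutions of higher order Painlevé VI systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the algebraic solutions with irreducible monodromy of the Fuji–Suzuki–Tsuda systems, the analogues of $\mathrm{P_{VI}}$ of order $2N-2$. Each solution is indexed by a $2\times2$ polynomial matrix. For rational exponents, the solution is algebraic if and only if this matrix is integral and all its Galois conjugates are positive. This is a nonlinear counterpart of the Beukers–Heckman criterion. We then prove a finiteness theorem for all orders and all exponents at once: apart from an explicit elliptic class, every algebraic solution comes by monomial substitution from one of finitely many matrices. In particular, the non-elliptic solutions have $O(N)$ branches, and their genus is bounded by an absolute constant.

## 1. Introduction

The general solution of a Painlevé equation is transcendental, but special values of the parameters allow rational and algebraic solutions. These are hardest to classify for $\mathrm{P_{VI}}$. Many were found by Hitchin, Dubrovin and Mazzocco, Kitaev, Boalch and others, see [4, 10]. Lisovyy and Tykhyy [18] showed with the aid of a computer that the list is complete. Up to symmetries, it consists of the Riccati and Picard solutions, three continuous families and 45 exceptional solutions.

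Much less is known in higher order. Clarkson, Gómez-Ullate, Grandati and Milson [7] constructed rational solutions of the $A_{2n}$ Noumi–Yamada systems from cyclic Maya diagrams, and the construction was shown to be exhaustive in [13]. For each order there are finitely many signatures, each carrying free integer parameters. We shall obtain an answer of the same shape for the higher order analogues of $\mathrm{P_{VI}}$, with a single finite list serving all orders.

These analogues are due to Fuji, Suzuki and Tsuda [12, 24, 25]. They are the Schlesinger equations

$$
A_0'=\frac{[A_t,A_0]}{t},\qquad A_1'=\frac{[A_t,A_1]}{t-1},\qquad (A_0+A_t+A_1)'=0, \tag{1.1}
$$

for $N\times N$ matrices with $\operatorname{rank}A_t=\operatorname{rank}A_1=1$. They preserve the monodromy of the Fuchsian system with residues $A_0,A_t,A_1$ at $x=0,t,1$. After reduction, (1.1) has order $2N-2$. For $N=2$ it is $\mathrm{P_{VI}}$, and Noumi–Yamada systems occur among its degenerations [15].

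Tsuda [25] found algebraic solutions of (1.1) in terms of universal characters. Classifications are known for Fuchsian systems of rank two with more singular points [5, 16]. To our knowledge, none is available for (1.1) with $N\ge3$.

We attach to the monodromy a $2\times2$ polynomial matrix $P(q)$ and prove the following.

1. For rational exponents, algebraicity is equivalent to an integrality and positivity condition on $P$ (Theorem 3.2).
2. There are finitely many matrices $\mathcal P(z_1,\dots,z_r)$, **independent of $N$**, such that every algebraic solution either is of elliptic type or arises from one of them by a substitution $z_j=c_jq^{m_j}$ or a limit of such substitutions (Theorem 5.6).
3. The non-elliptic algebraic solutions have uniformly bounded genus and $O(N)$ branches (Corollary 5.7).

The linear model for these statements is the classification of algebraic hypergeometric functions by Beukers and Heckman [3]. The idea of using Hodge theory to pass to an equivalent unitary local system comes from Lam, Landesman and Litt [16]. In our setting the unitary model varies with the Galois conjugate, so in general it does not produce a finite group. We use it instead to show that $P$ is built from boundedly many binomials, by an extension to cyclotomic coefficients of a finiteness theorem of Bell and Bober [2].

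The paper is organized as follows. Section 2 introduces characteristic matrices. Section 3 proves the criterion, and Section 4 the result on binomials. Section 5 contains the classification, and Section 6 works out two families.

We work throughout with monodromy data, and we do not treat reducible monodromy. The finite list is obtained by a compactness argument, and determining it explicitly remains open.

## 2. Characteristic matrices

A *triple* of rank $N$ is an irreducible triple $(A,R_1,R_2)$ in $GL_N(\mathbb C)$ with $\operatorname{rank}(R_i-1)=1$, taken up to simultaneous conjugation. It records the monodromy at $0,t,1$. Define

$$
\sigma(A,R_1,R_2)=(A,\,R_1R_2R_1^{-1},\,R_1),\qquad \pi(A,R_1,R_2)=(A,\,A^{-1}R_2A,\,R_1).
$$

The *orbit* of a triple is its orbit under these two moves. Words of even length describe analytic continuation in $t$, and the triples they produce are the *branches* of the solution. Up to orientation, the loops around $t=0$ and $t=1$ act by $\tau=\pi\sigma$ and $\sigma^2$.

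An algebraic solution has a finite orbit, and the converse holds for non-resonant exponents [8, Theorem A]. Our task is therefore to describe the finite orbits. The *genus* of a finite orbit is that of the covering of the $t$-line defined by its branches.

**Definition 2.1.** A *characteristic matrix* of degree $N$ is a matrix $P\in M_2(\mathbb C[q])$ such that

- $P_{11}$ and $P_{22}$ are monic of degree $N$ and do not vanish at $0$;
- $P_{12}$ and $P_{21}$ are nonzero, with $P_{12}(0)=0$, $\deg P_{12}\le N$ and $\deg P_{21}<N$.

Matrices related by a *gauge* $(P_{12},P_{21})\mapsto(cP_{12},P_{21}/c)$ are identified. We call $P$ *reduced* if its entries have no common root. We write

$$
D=\det P,\qquad \rho=\frac{P_{12}P_{21}}{P_{11}P_{22}},\qquad \alpha=\frac{P_{12}}{P_{11}}(\infty),\qquad \beta=\frac{P_{21}}{P_{11}}(0).
$$

Given a triple, write $R_i=1+v_i\varphi_i$. Let $v$ be the matrix with columns $v_i$, and $\varphi$ the matrix with rows $\varphi_i$. Set $a(q)=\det(q-A)$ and

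$$
S(q)=S_\infty+\varphi\,(1-qA^{-1})^{-1}v,\qquad S_\infty=\begin{pmatrix}1&-\varphi_1v_2\\0&1\end{pmatrix},\qquad P=aS. \tag{2.1}
$$

**Proposition 2.2.**

(i) *The matrix $P$ is a characteristic matrix, with $P_{ii}=\det(q-AR_i)$ and $D=a\det(q-AR_1R_2)$. The triple is determined by $P/a$.*

(ii) *If $P$ is reduced of degree $N$ and $a$ is any monic divisor of $D$ of degree $N$, then $P/a$ comes from a triple of rank $N$.*

(iii) *The moves act by*

$$
\sigma P=\begin{pmatrix}-\beta&1\\1&0\end{pmatrix}P\begin{pmatrix}-\alpha&1\\1&0\end{pmatrix},\qquad 
\pi P=\begin{pmatrix}0&q\\1&0\end{pmatrix}P\begin{pmatrix}0&1\\q^{-1}&0\end{pmatrix}. \tag{2.2}
$$

*Proof.* (i) The determinant formulas follow from $R_1R_2=1+vS_\infty^{-1}\varphi$ and $\det(1+XY)=\det(1+YX)$. A subspace stable under $A$ is stable under $R_i$ exactly when it contains $v_i$ or lies in $\ker\varphi_i$. Hence irreducibility is equivalent to two conditions: $S_{12}S_{21}\ne0$, and the vectors $A^kv_i$ and the covectors $\varphi_iA^k$ span. The second condition says that (2.1) is a minimal realization of $S$. Minimal realizations are unique up to conjugation [14].

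(ii) The characteristic polynomial of a minimal realization is the least common denominator of all minors of $S$ [14], which here is $a$. The condition $S_{12}(0)=0$ forces the stated form of $S_\infty$. Finally, $\det R_i=S_{ii}(0)\neq0$.

(iii) We have $\alpha=-\varphi_1v_2$ and $\beta=\varphi_2v_1/\det R_1$. Under $\sigma$, the new first reflection has vector $v_2-\alpha v_1$ and covector $\varphi_2-\beta\varphi_1$. Under $\pi$, it has vector $A^{-1}v_2$ and covector $\varphi_2A$. Substitute these in (2.1). ∎

The moves commute with removing a common factor of the entries, so it suffices to classify reduced matrices. The degree of the reduced matrix is the *reduced rank* of the solution. The diagonal entries occurring in an orbit are its *diagonal polynomials*. We say that $P$ is *torsion* if $P_{11}(0)$ and all roots of $D$ are roots of unity. This is the case when the exponents are rational.

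**Proposition 2.3.** *Suppose that $\tau^w$ fixes $P$ and $\pi P$, with $w\geq1$. Then $w$, $D$ and $P_{11}(0)$ leave only finitely many possibilities for $P$. If $P$ is torsion, all roots of $P_{11}P_{22}$ are roots of unity.*

*Proof.* By (2.2), $\tau$ fixes $P_{11}$ and multiplies $P_{12}$ and $P_{21}$ by $q$ and $q^{-1}$ modulo $P_{11}$. Hence there is a constant $c$ with

$$
(q^w-c)P_{12}\equiv(q^w-c)P_{21}\equiv0 \pmod{P_{11}}. \tag{2.3}
$$

Every root of $P_{11}$ is therefore a root of $q^w-c$ or of $D$. At least one is a root of $q^w-c$, because $P_{11}\nmid P_{12}$. Multiplying the $w$-th powers of all the roots expresses some power $c^j$, $1\le j\le N$, in terms of $P_{11}(0)$ and roots of $D$. This leaves finitely many choices for $P_{11}$, and in the torsion case its roots are roots of unity.

The same applies to $P_{22}$. Finally, $P_{12}P_{21}=P_{11}P_{22}-D$ has finitely many factorizations up to gauge. ∎

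**Corollary 2.4.** *A solution with $n$ branches has reduced rank $N\le 2n-1$.*

*Proof.* By (2.3), each polynomial $\gcd(P_{ii},P_{12},P_{21})$ has degree at least $N-n$. These two polynomials are coprime and divide $P_{21}$, so $2(N-n)\le N-1$. ∎

In particular, rational solutions have reduced rank one. For $\mathrm{P_{VI}}$, compare [19].

## 3. Positivity and a criterion for algebraic solutions

Proposition 2.2(ii) lets us distribute the roots of $D$ freely between $x=0$ and $x=\infty$. One distribution is distinguished.

**Definition 3.1.** Let $P$ be reduced, with all roots of $D$ on the unit circle. List the roots in cyclic order, with multiplicity. An *alternating factor* of $D$ is a monic polynomial $a$ formed from every second root. We say that $P$ is *positive* if the triple of $P/a$ is unitary for an alternating factor $a$.

Positivity is a finite condition of linear algebra. It forces the roots of $P_{11}$ and $P_{22}$ to interlace those of $a$ and of $D/a$.

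**Theorem 3.2.** *A reduced torsion matrix $P$ has a finite orbit if and only if the coefficients of $P_{11}$ and $P_{22}$ are algebraic integers and every Galois conjugate of $P$ is positive.*

We use three standard results. "Variation" means polarized complex variation of Hodge structure.

- **(H1)** An irreducible local system $\mathcal V$ on a smooth quasi-projective variety corresponds to a parabolic Higgs bundle $(E,\theta)$. The bundles $(E,\lambda\theta)$, $\lambda>0$, give a continuous family of local systems $\mathcal V_\lambda$. In this family, quasi-unipotent local monodromies keep their conjugacy classes, and a determinant of finite order stays fixed. If $\mathcal V_\lambda\cong\mathcal V$ for some $\lambda\ne1$, then $\mathcal V$ underlies a variation. See [20, Ch. 10] and [22, 23].
- **(H2)** For an irreducible variation on a punctured curve, the graded Deligne extension is a stable parabolic Higgs bundle of degree zero [22].
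- **(H3)** For a variation $V$ on a punctured sphere, $H^1(\mathbb P^1,j_*V)$ is a polarized Hodge structure, and in families these structures form a variation. They are computed by the filtered complex $\bar V\to\bar V'\otimes\Omega^1(\log)$, whose spectral sequence degenerates. Here $\bar V$ is the extension with residue eigenvalues in $[0,1)$, and $\bar V'$ consists of the sections whose value at each puncture lies in the image of the residue. See [9, 21, 26].

*Proof of Theorem 3.2.* Suppose the conditions hold. By Gauss's lemma, there is a gauge in which $P$ has coefficients in the ring of integers of a number field. The moves preserve this property, since $P_{11}(0)$ and $P_{22}(0)$ are units. Every conjugate of every diagonal polynomial is the characteristic polynomial of a unitary matrix. Hence there are finitely many diagonal polynomials, and the orbit is finite.

Conversely, let the orbit be finite. Integrality follows from Proposition 2.3. The conjugates of $P$ also have finite orbits, so it suffices to prove that the triple $V$ of $P/a$ is unitary when $a$ is alternating.

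*Step 1: $V$ underlies a variation.* Let $X$ be the covering of $\mathbb P^1\setminus\{0,1,\infty\}$ defined by the branches, and let $\mathcal U\to X$ be the family of four-punctured spheres. Since $\pi_1(X)$ is free, we can extend $V$ to a local system $\mathcal V$ on $\mathcal U$ by choosing an intertwiner of determinant one for each generator.

For $\lambda$ near $1$, the restriction of $\mathcal V_\lambda$ to a fibre is a triple with the same local conjugacy classes, fixed by $\pi_1(X)$. There are finitely many such triples by Proposition 2.3, so the restriction is $V$. The determinant is fixed, so $\mathcal V_\lambda\cong\mathcal V$, and (H1) applies.

*Step 2: a variation of rank two.* Let $q=e^{2\pi is}$, with $s$ rational and $D(q)\neq0$. Let $V_s$ be the triple $(q^{-1}A,R_1,R_2)$. By (H3), the spaces $H^1(\mathbb P^1,j_*V_s)$ form a variation $\mathbb L_s$ on $X$.

Each class has a unique cocycle taking the values $0,\,c_1v_1,\,c_2v_2$ on the three generators, so $\mathbb L_s$ has rank two. By the cocycle rule, $\sigma$ and $\pi$ act on $(c_1,c_2)^T$ by the left factors in (2.2).

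Choose $w$ as in Proposition 2.3. Then $\tau^w$ acts on $\mathbb L_s$ with eigenvectors $e_2$ and $P(q)e_1$, while $\pi\tau^w\pi$ acts with eigenvectors $e_1$ and $P(q)e_2$. In each case the ratio of the eigenvalues is a constant times $q^w$. So, for all but finitely many $q$, the local system $\mathbb L_s$ is not a sum of two lines. By Griffiths transversality, its two Hodge levels satisfy

$$
|p_1(s)-p_2(s)|\le1. \tag{3.1}
$$

*Step 3: Hodge numbers.* Let $\chi_p(s)$ be the Euler characteristic of $\operatorname{gr}^p\bar V_s$. At $x=t$ and $x=1$ the image of the residue is a line. Let $n_p$ be the number of these two lines that have Hodge level $p$. Since $\Omega^1(0+\infty)$ is trivial, (H3) gives

$$
h^p(\mathbb L_s)=\chi_{p-1}(s)+n_{p-1}-\chi_p(s). \tag{3.2}
$$

Therefore $p_1+p_2=\deg\bar V_s+\text{const}$. This degree jumps by one in one direction at each root of $a$, and in the other direction at each root of $D/a$. The roots alternate, so $p_1+p_2$ takes at most two consecutive values. By (3.1), all the levels $p_i(s)$ lie in a fixed set of two consecutive integers.

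Let $\delta_p$ be the parabolic degree of $\operatorname{gr}^p\bar V_s$, which is independent of $s$. Let $\omega_p\in[0,n_p]$ be the sum of its weights at $t$ and $1$. Each weight at $0$ or $\infty$ has mean $\frac12$ over $s\in[0,1]$, so the step function $\chi_p$ has mean $\delta_p-\omega_p$.

Suppose that $V$ has extreme levels $p_-<p_+$. Then $\delta_{p_-}<0<\delta_{p_+}$ by (H2). By (3.2), $h^{p_-}$ and $h^{p_++1}$ have the positive means $\omega_{p_-}-\delta_{p_-}$ and $\delta_{p_+}+n_{p_+}-\omega_{p_+}$. So both levels occur, although they differ by at least two. This is a contradiction. Hence $V$ has a single level and is unitary. ∎

We record the consequences needed later. Write $f^*(q)=\overline{f(1/\bar q)}$. If $f(0)=1$, then $\arg f$ denotes the branch in the unit disc that vanishes at $0$.

**Proposition 3.3.** *Let $P$ be reduced and torsion, with a finite orbit. The following hold for $P$ and all its conjugates.*

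(a) *$P_{21}/P_{11}$ is a constant multiple of $(P_{12}/P_{11})^*$, and $\rho^*=\rho$.*

(b) *If $f$ is $D/P_{11}^2$ or a ratio of diagonal polynomials, then $|\arg(f/f(0))|\le2\pi$.*

(c) *Let $Q=\det(q-AR)$ be a diagonal polynomial with $R$ conjugate to $R_i$, and let $f=Q/P_{ii}$. Then $f(0)=1$ and $|\arg f|\le\pi$. Moreover $\arg f=0$ almost everywhere on the arcs of the unit circle where $0<\rho<1$.*

(d) *$\alpha\beta$ is a sum of four roots of unity.*

*Proof.* In the unitary triple, take the $v_i$ to be unit vectors. Then $\varphi_i=\epsilon_iv_i^\dagger$, where $\epsilon_i=\det R_i-1$ satisfies $\operatorname{Re}(1/\epsilon_i)=-\frac12$. By (2.1),

$$
\Phi:=\operatorname{diag}(\epsilon_1,\epsilon_2)^{-1}S=(\text{skew-Hermitian constant})+\tfrac12\,v^\dagger\,\frac{1+qA^{-1}}{1-qA^{-1}}\,v .
$$

So $\operatorname{Re}\Phi\ge0$ in the disc, and $H=\Phi/i$ is Hermitian on the circle. This gives (a).

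The functions $\Phi_{ii}$ and the Schur complement $\det\Phi/\Phi_{11}$ have nonnegative real part, for every matrix in the orbit. This gives the bounds in (b) and (c).

Where $0<\rho<1$ we have $\det H>0$, so $H_{11}$ and $H_{22}$ have the same sign. Both moves preserve $\det H$ and turn $H_{11}$ into the new $H_{22}$. Hence all diagonal entries of $H$ in the orbit have the same sign there, which completes (c).

For (d), put $\delta=P_{22}(0)/P_{11}(0)$. Computing $\operatorname{tr}R_1R_2$ shows that the roots of $x^2-(1+\delta-\alpha\beta)x+\delta$, multiplied by $\det R_1$, are eigenvalues of $R_1R_2$ or equal to $1$. They are thus algebraic integers all of whose conjugates have modulus one. By Kronecker's theorem they are roots of unity. ∎

## 4. Products of binomials

To obtain statements uniform in $N$, we work with sequences. Fix a nonprincipal ultrafilter on the indices $n$. Limits and the words "almost all" refer to this ultrafilter, and "fixed" means independent of $n$.

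Let $\Omega$ be the field of sequences in $\mathbb C(q)$, two sequences being identified if they agree for almost all $n$. A *monomial* is a sequence $\xi=(\zeta_nq^{d_n})$, where the $\zeta_n$ are roots of unity. Its degree $(d_n)$ lies in a totally ordered group. The torsion subgroup of the group of monomials consists of the fixed roots of unity. It is divisible, so we may choose a complement $\Lambda$.

**Proposition 4.1.** *Let $z_1,\dots,z_r\in\Lambda$ be multiplicatively independent, and let $K$ be a number field. Choose $\iota\in\operatorname{Gal}(\bar{\mathbb Q}/K)$ and $q$ on the unit circle at random. Then the distribution of $(z_{1,n}^\iota(q),\dots,z_{r,n}^\iota(q))$ tends to Haar measure on the compact torus.*

*Proof.* Apply Weyl's criterion. A nontrivial product of the $z_j$ either has nonzero degree, and then its mean is zero, or consists of roots of unity of order tending to infinity, and then its mean tends to zero. ∎

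In particular, the group algebra $\bar{\mathbb Q}[\Lambda]$ embeds in $\Omega$. Let $\mathcal F\subset\Omega$ be its field of fractions.

**Proposition 4.2.** *Let $f=(f_n)$ satisfy $f_n(0)=1$, with all finite zeros and poles at roots of unity. Suppose that $|\arg f_n^\iota|\le C$ in the unit disc for all $n$ and all conjugates. Then $f$ is a finite product $\prod(1-\xi_j)^{\pm1}$, where the $\xi_j$ are monomials of positive degree $O(\deg f_n)$.*

*Proof.* Write $f=\exp\sum\lambda_kq^k=\prod(1-w_kq^k)$. The $w_k$ are cyclotomic integers, and

$$
k\lambda_k=-\sum_{d\mid k}d\,w_d^{k/d}. \tag{4.1}
$$

Let $\|\cdot\|$ denote the root mean square over conjugates. It is at least $1$ on nonzero algebraic integers. Parseval's identity gives

$$
\sum_k\|\lambda_k\|^2\le2C^2. \tag{4.2}
$$

By (4.1), the sets $\{k:\lambda_k\ne0\}$ and $\{k:w_k\ne0\}$ have the same minimal elements for divisibility, and $\lambda_k=-w_k$ at those elements. By (4.2), there are at most $2C^2$ of them, say $k_1<\dots<k_s$.

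Call two sequences of integers *commensurable* if their ratio is fixed. Let $d$ be the greatest common divisor of those $k_i$ that are commensurable with $k_1$. If $k_i$ divides $jd$ with $j$ fixed, then $k_i$ is commensurable with $d$, because $k_i\ge d$. So every divisor $k$ of $jd$ with $w_k\ne0$ or $\lambda_k\neq0$ is a multiple of $d$. Set

$$
h=\exp\sum_j\lambda_{jd}\,q^j=\sum_jh_jq^j .
$$

Then $h$ agrees with $\prod(1-w_{jd}q^j)$ to every fixed order. Hence $h_j$ and $j\lambda_{jd}$ are algebraic integers for fixed $j$. Also $\log h(q^d)$ is the mean of $\log f(\omega q)$ over $\omega^d=1$, so $|\arg h^\iota|\le C$.

*The series $h$ is rational.* We adapt an argument of Cantor [6]. Fix an integer $p>2C/\pi$. Then $h^{1/p}=(1+g)/(1-g)$ with $|g|<1$ and $g(0)=0$. So $h=U/V$, where $|U|,|V|\le2^p$ and $V(0)=1$.

The Hankel determinant $\Delta_j=\det(h_{a+b+1})_{0\le a,b<j}$ equals the leading $j\times j$ minor of the coefficient matrix of

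$$
V(x)V(y)\frac{h(x)-h(y)}{x-y}=V(y)\frac{U(x)-U(y)}{x-y}-U(y)\frac{V(x)-V(y)}{x-y}.
$$

Estimating the Hilbert–Schmidt norm of this block gives

$$
|\Delta_j|^{2/j}\le\frac{C_1}{j}\sum_{k<2j}k\,(|U_k|^2+|V_k|^2).
$$

Average over conjugates and pass to the limit in $n$. The right side becomes $C_1j^{-1}\sum_{k<2j}kE_k$ with $\sum E_k<\infty$, which is less than $1$ for large $j$. Since $\Delta_j$ is an algebraic integer, it vanishes for every large fixed $j$.

By Kronecker's rationality criterion, $h$ agrees to every fixed order with a finite product $\prod(1-x_iq)^{e_i}$. Here the $e_i$ are nonzero integers, and the $x_i$ are distinct nonzero sequences of algebraic numbers of bounded degree over $\mathbb Q^{\rm ab}$.

*The $x_i$ are roots of unity.* The sums $s_j=\sum e_ix_i^j=-j\lambda_{jd}$ are algebraic integers whose conjugates are $O(j)$. Moreover $e_ix_i^j\prod_{l\ne i}(x_i-x_l)$ is a linear combination of boundedly many terms $s_j,s_{j+1},\dots$, with coefficients that are fixed polynomials in the $x_l$. So the largest Weil height $\eta$ of the $x_i$ satisfies

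$$
j\eta\le C_2(\eta+\log 2j)
$$

for every fixed $j$. Hence $\eta\to0$. By Amoroso and Zannier [1], nonzero numbers of bounded degree over $\mathbb Q^{\rm ab}$ that are not roots of unity have height bounded away from zero. This proves the claim.

*Iteration.* Divide $f$ by $\prod(1-x_iq^d)^{e_i}$, noting that $d\le k_1\le\deg f$. This kills $\lambda_k$ for all $k$ commensurable with $d$. It changes the other $\lambda_k$ only at multiples of $d$ with $k/d\to\infty$, and there by $O(d/k)$. The quotient satisfies the hypothesis with a larger constant, so we can repeat the construction.

The successive values of $k_1$ increase and are pairwise incommensurable. At each of them the *original* function has $\|\lambda_{k_1}\|\ge1-o(1)$. By (4.2), the process reaches the function $1$ after at most $2C^2$ steps. ∎

## 5. Classification of algebraic solutions

An orbit may be long simply because the moves slide $P_{12}$ past a gap in its exponents. We first isolate the places where something else happens. They play the role that block coordinates play in [7].

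**Definition 5.1.** A characteristic matrix is a *corner* of length $\ell$ if $\alpha\beta\ne0$ and $\operatorname{ord}_0P_{12}=N-\deg P_{21}=\ell$. Its *shifts* $P^{(j)}$, $0\le j<\ell$, have the same diagonal and the off-diagonal entries $q^{-j}P_{12}$ and $q^jP_{21}$. We set

$$
\hat\pi P=\begin{pmatrix}P_{22}&q^\ell P_{21}\\q^{-\ell}P_{12}&P_{11}\end{pmatrix}.
$$

By Proposition 3.3(a), every matrix in a finite torsion orbit is a shift of a corner. The corners in the orbit are permuted by $\sigma$ and $\hat\pi$.

**Proposition 5.2.** *Suppose that a set of at most $\kappa$ corners of degree $N$ is stable under $\sigma$ and $\hat\pi$. Then the orbit of each of them has at most $\kappa N$ elements and genus at most $\kappa$.*

*Proof.* We have $\pi P^{(j)}=(\hat\pi P)^{(\ell-1-j)}$, and $\sigma P^{(j)}=(\hat\pi P)^{(\ell-j)}$ for $j\ge1$. So the set of shifts is stable under both moves, and $\sigma^2$ fixes every shift that is not a corner. The total ramification over $t=1$ is therefore at most $\kappa$. The Riemann–Hurwitz formula gives $2g\le\kappa$. ∎

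**Definition 5.3.** A *family* consists of a matrix $\mathcal P$ over $\bar{\mathbb Q}(z_1,\dots,z_r)$, a nonzero Laurent polynomial $\Delta$ over $\bar{\mathbb Q}$, an integer $\kappa$, and a cone $\mathcal C\subset\mathbb Q^r$ given by finitely many linear equations and strict inequalities. We require that, for all integral $m\in\mathcal C$ and all $c\in(\mathbb C^*)^r$ with $\Delta(c)\ne0$, the *specialization*

$$
\mathcal P(c_1q^{m_1},\dots,c_rq^{m_r})
$$

is, up to a scalar rational factor, a reduced corner lying in a set of at most $\kappa$ corners stable under $\sigma$ and $\hat\pi$. The *members* of the family are the matrices in the orbits of specializations, together with their reduced limits for fixed $m$ and fixed degree.

A reduced matrix of degree $N$ is *elliptic* if it comes from the following construction. Take a covering $E\to\mathbb P^1$ of genus one and degree at most $2N$, totally ramified over $0,\infty$ and simply branched over $t,1$. Form the direct image of a rank one local system of finite order on $E$ punctured over $0$ and $\infty$. Remove the summand on which $R_1,R_2$ act trivially, and multiply $A$ by an arbitrary scalar.

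For $N=2$, double coverings give the solutions of Picard and Hitchin, whose number of branches is unbounded.

**Proposition 5.4.** *There is a constant $\kappa_0$ with the following property. If $P$ is reduced and torsion, its orbit is finite and $D$ is a square, then $P$ is elliptic or has at most $\kappa_0$ diagonal polynomials.*

*Proof.* The factor $a=\sqrt D$ is alternating for every conjugate. So all conjugates of the group $G$ generated by the triple of $P/a$ are unitary. The traces in $G$ are integer polynomials in $\operatorname{tr}A^k$, $\varphi_iA^kv_j$ and $(\det R_i)^{-1}$, and these are integers of one number field. Thus $G$ has finitely many traces, and it is finite by Burnside's theorem.

Let $W$ be the normal subgroup generated by $R_1$ and $R_2$. A reflection acts nontrivially on only one irreducible summand. So Clifford theory gives $\mathbb C^N=V_0\oplus\dots\oplus V_{k-1}$, with distinct irreducible $W$-modules permuted cyclically by $A$. Let $W_0$ be the reflection group induced on $V_0$. Every diagonal polynomial is $\det(q-AR)$ for a reflection $R$ of $W_0$, so we may assume that $W_0$ is large.

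By the Shephard–Todd classification [17], there are then two cases.

- $W_0=G(m,p,n)$, with a unique system of imprimitivity. Then $G$ is monomial.
- $W_0=S_{n+1}$, and $A^k$ acts on $V_0$ as a scalar times a permutation. Then $G$ becomes monomial after adding to each $V_j$ a line fixed by $W$.

A monomial representation is the direct image of a rank one local system under a covering $E\to\mathbb P^1$. Each $R_i$ is either diagonal or an involution exchanging two sheets. If $\nu$ of them are of the second kind and $l$ points lie over $\{0,\infty\}$, then $2g(E)-2=\nu-l$. Either $g(E)=1$ and $P$ is elliptic, or $g(E)=0$.

In the second case, mark on $E$ these $l$ points and the $2-\nu$ singular points coming from diagonal reflections. This gives four marked points. Up to the added factor, a diagonal polynomial is a product of binomials $q^e-c$, one for each of the at most four components of the preimage of a simple closed curve. The pair $(e,c)$ depends only on which marked points the component encloses. So the number of diagonal polynomials is bounded. ∎

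The main step is the following.

**Proposition 5.5.** *Let $P_n$ be reduced, torsion, non-elliptic corners of degree $N_n$ with finite orbits. Then there are a family and a constant $C$ such that, for almost all $n$, the matrix $P_n$ is a specialization with $|m|\le CN_n$.*

*Proof.* Regard $P=(P_n)$ as a matrix over $\Omega$. We put all corners in the gauge $\alpha=1$.

*Step 1: $P$ depends on finitely many monomials.* By Propositions 2.3, 3.3(b) and 4.2, the field $\mathcal F$ contains $D/P_{11}^2$ and all ratios of diagonal polynomials. Hence it contains $\rho$, and also the leading terms $\rho_0$ and $\rho_\infty$ of $\rho$ at $q=0$ and $q=\infty$. It contains $\beta$ by Proposition 3.3(d). From (2.2),

$$
\begin{aligned}
(\sigma P)_{11}&=P_{22}+\beta P_{11}-\beta P_{12}-P_{21},\\
(\sigma\hat\pi P)_{11}&=P_{11}+\frac{\rho_0\rho_\infty}{\beta}P_{22}-\rho_\infty P_{12}-\frac{\rho_0}{\beta}P_{21}.
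\end{aligned}
$$

These are linear equations for $P_{12}$ and $P_{21}$. Their determinant $\rho_0-\rho_\infty$ is nonzero, since its two terms have degrees $\ell$ and $-\ell$. So $P/P_{11}$ has entries in $K(L)$, where $K$ is a number field stable under complex conjugation and $L\subset\Lambda$ is a lattice with a basis $z_1,\dots,z_r$ of degrees $O(N_n)$.

Let $L_0\subset L$ be the subgroup of degree zero. The ring $\mathcal R=K(L_0)[L]$ is a Laurent polynomial ring over $K(L_0)$. Leading terms of nonzero elements of $K(L)$ are units of $\mathcal R$. Multiply $P$ by a scalar to obtain $\mathcal P\in M_2(\mathcal R)$.

The operations $\sigma$ and $\hat\pi$, followed by the gauge, have only leading terms as coefficients. They therefore preserve $M_2(\mathcal R)$, as well as the determinant. Let $\mathcal S$ be the set of matrices obtained from $\mathcal P$ by finitely many of these operations.

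We claim that $\mathcal S$ is finite. By unique factorization in $\mathcal R$ and the condition $\alpha=1$, it suffices to show that only finitely many diagonal entries occur. If $D_n$ is a square for almost all $n$, this follows from Proposition 5.4. In Steps 2 and 3 we assume that it is not.

*Step 2: an open region of definiteness.* Let $T$ be the torus $|z_1|=\dots=|z_r|=1$. A *wall* is a subset $\{\chi=\zeta\}$, where $\chi\in L$ is primitive of positive degree and $\zeta$ is a fixed root of unity.

By Proposition 4.2, the divisor of $D/P_{11}^2$ consists of walls. One of them has odd multiplicity, since otherwise $D_n$ would be a square. Put $u=P_{12}/P_{11}$. By Proposition 3.3(a),

$$
\rho(1-\rho)=\gamma\,uu^*\cdot\frac{D}{P_{11}^2}\cdot\frac{P_{11}^2}{P_{22}^2},
$$

where $\gamma\in K(L)$ is constant in $q$. Thus $\gamma$ equals its own leading term and lies in $K(L_0)$.

Along a wall, $\gamma$ has order zero, and $u$ and $u^*$ have equal orders. So $\rho(1-\rho)$, which is real on $T$, changes sign across a wall. Hence the open set

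$$
O=\{z\in T:0<\rho(z)<1\}
$$

is not empty.

*Step 3: the diagonal entries avoid $O$.* Let $f=Q/P_{ii}\in K(L)$ correspond to a diagonal entry of a matrix in $\mathcal S$, with $i$ as in Proposition 3.3(c). Write $f=\prod(1-\xi_j)^{\pm1}$ by Proposition 4.2. On the unit circle,

$$
\arg f=\pi\sum_j\pm B(\xi_j),\qquad B(e^{2\pi i\theta})=\{\theta\}-\tfrac12 .
$$

The right side is a function on a compact torus $T'$ that maps onto $T$. It is continuous off the walls. All the $\xi_j$ have positive degree, so its jump across a wall is, up to sign, $\pi$ times the multiplicity of that wall in the divisor of $f$.

By Propositions 3.3(c) and 4.1, this function is bounded by $\pi$ and vanishes over $O$. Hence the walls of $f$ have multiplicity at most two in absolute value and do not meet $O$.

Only finitely many walls are possible. Indeed, all but finitely many primitive characters $\chi$ map $O$ onto the whole circle. For each remaining $\chi$, the image $\chi(O)$ contains an arc. Since $f$ is defined over $K$, all $K$-conjugates of $\zeta$ must avoid this arc, which bounds the order of $\zeta$.

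The function $f$ is determined by its divisor, because $f(0)=1$. Therefore $\mathcal S$ is finite.

*Step 4: specialization.* Write the entries of the matrices in $\mathcal S$ as quotients of Laurent polynomials. Let $\mathcal C$ be the cone of those $m$ that vanish on $L_0$ and order the finitely many monomials involved as the degree does. Let $\Delta$ be the product of the top and bottom homogeneous parts of these polynomials.

For $m\in\mathcal C$ and $\Delta(c)\ne0$, the substitution $z_j=c_jq^{m_j}$ commutes with taking leading terms. It therefore turns $\mathcal S$, up to a scalar factor, into a set of corners stable under $\sigma$ and $\hat\pi$. This defines a family with $\kappa=|\mathcal S|$. For almost all $n$, the $n$-th terms of $z_1,\dots,z_r$ satisfy these finitely many conditions, and the specialization they define is $P_n$. ∎

**Theorem 5.6.** *There is a finite list of families such that a reduced characteristic matrix, of any degree, has a finite orbit if and only if it is elliptic or is a member of a family in the list.*

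*Proof.* Elliptic matrices have finite orbits, because their projective monodromy is finite. Specializations with fixed $m$ have orbits of bounded size by Proposition 5.2. Being fixed by a given word is a closed condition, so their limits have finite orbits too.

For the converse, consider first torsion matrices. There are countably many pairs consisting of a family and an integer $C$. Say that such a pair *covers* a corner of degree $N$ if the corner is a specialization with $|m|\le CN$.

Suppose that no finite set of pairs covers all reduced, torsion, non-elliptic corners with finite orbit. Then we can choose such a corner $P_n$ not covered by the first $n$ pairs, and this contradicts Proposition 5.5. We thus obtain a finite list, and in each degree only finitely many $m$ are needed.

Now let $P$ be any reduced matrix of degree $N$ with a finite orbit. Realize it by a triple, and extend the triple to $\mathcal U$ as in the proof of Theorem 3.2. Consider the representations of $\pi_1(\mathcal U)$ for which the $2\times2$ minors of $R_1-1$ and $R_2-1$ vanish.

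The arithmetic Galois action replaces a local monodromy $R$ by a conjugate of $R^e$, with $e\in\hat{\mathbb Z}^\times$. Since $R^e-1$ is a multiple of $R-1$, this action preserves the conditions on the minors. The locus is therefore special in the sense of Esnault and Kerz, and quasi-unipotent representations are Zariski dense in it [11, Theorem 5.2].

Let $Z$ be an irreducible component through our representation. Remove the closed subset where the restriction to a fibre is not a triple with a reduced matrix. Torsion matrices are dense in $Z$, and all of them are fixed by $\pi_1(X)$.

For the non-elliptic ones, there are finitely many choices of the family, of $m$, and of the word (modulo $\pi_1(X)$) leading to the specialization. For the elliptic ones, a rescaling of $A$ gives $D=a^2$, $a\mid q^d-1$ and $P_{11}(0)=-a(0)$, with $d\le2N$. By Proposition 2.3, they are rescalings of finitely many matrices.

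One of these finitely many alternatives holds on a dense subset of $Z$. The rescalings of one matrix form a closed set, so in the elliptic case $P$ is elliptic. In the other case, the specializations of degree $N$ with the given $m$ form a constructible set. So $P$ is a limit of matrices in their orbits, and is a member of the family. ∎

**Corollary 5.7.** *There is an absolute constant $\kappa$ such that every non-elliptic algebraic solution of (1.1) whose monodromy is a triple has genus at most $\kappa$. If its reduced rank is $N$, then its number of branches $n$ satisfies*

$$
\frac{N+1}{2}\le n\le\kappa N .
$$

*Proof.* Combine Theorem 5.6 with Proposition 5.2 and Corollary 2.4. Passing to a limit replaces the covering by a quotient, which increases neither the degree nor the genus. ∎

## 6. Examples of families

We give two families, each of which contains solutions of arbitrarily large reduced rank.

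**Example 6.1.** Let

$$
\mathcal P(X,Y,Z)=\begin{pmatrix}(1-XY)(1-Z)&X(1-Y)(1-Z)\\(1-Y)(1-Z)&(1-XZ)(1-Y)\end{pmatrix},
$$

with $X=c_1q^{m_1}$, $Y=c_2q^{m_2}$, $Z=c_3q^{m_3}$ and all $m_j>0$. Then $\alpha=\beta=1$, and

$$
\det\mathcal P=(1-X)(1-Y)(1-Z)(1-XYZ).
$$

Up to gauge, $\sigma\mathcal P(X,Y,Z)=\mathcal P(Y,Z,X)$ and $\hat\pi\mathcal P(X,Y,Z)=\mathcal P(X,Z,Y)$, so there are six corners. For generic $c$ we obtain a solution of reduced rank $N=m_1+m_2+m_3$, with $2N$ branches and genus zero.

**Example 6.2.** Put $G=(1+Z)(1+X+X^2)$ and

$$
\mathcal P(X,Z)=\begin{pmatrix}(1+Z)(1-X^3Z)&-XZ\,G\\G&(1+X+X^2)(1-XZ^2)\end{pmatrix},
$$

with $X=c_1q^{m_1}$, $Z=c_2q^{m_2}$ and $0<m_1<m_2$. Here

$$
\det\mathcal P=(1+Z)(1+X^2Z)(1+X+X^2)(1+XZ+X^2Z^2).
$$

The operation $\hat\pi\sigma$ fixes $P_{11}$. It replaces $P_{12}$ by $P_{12}-P_{11}$, multiplied by the monomial that restores its leading term. Iterating gives the following four cycles, whose union is stable under $\hat\pi$.

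| $P_{11}$ | lowest monomial of $P_{12}$ at successive corners |
|---|---|
| $(1+Z)(1-X^3Z)$ | $XZ,\ X,\ X$ |
| $(1+X+X^2)(1-XZ^2)$ | $XZ,\ Z$ |
| $1-X^3Z^2$ | $Z,\ X,\ X,\ Z/X,\ X,\ X$ |
| $(1-Z/X)(1+X+X^2)(1+X^2Z)$ | $Z/X$ |

The move $\sigma$ permutes these twelve corners in four cycles of length three. For generic $c$, the solution has reduced rank $3m_1+2m_2$, exactly $6(m_1+m_2)$ branches, and genus one. It is not elliptic, because the determinant is not a square. It does not belong to Example 6.1, which has only three diagonal polynomials. To our knowledge this family is new.
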